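\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of Claim~\theclaim]}{\end{proof}}

\newcommand{\cn}{\mathsf{cn}}
\newcommand{\dagw}{\mathsf{dagw}}
\newcommand{\ent}{\mathsf{ent}}
\newcommand{\Reach}{\mathsf{Reach}}
\newcommand{\Win}{\mathsf{Win}}

\title{The Monotonicity Cost of the DAG-Width Game is Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the DAG-width game, cops try to catch a visible robber who runs along directed paths.
The DAG-width of a digraph is the number of cops needed to win \emph{monotonically}, that is, without ever letting the robber's territory grow.
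Kreutzer and Ordyniak [WG 2008] showed that monotonicity can require additional cops.
Whether the monotone cop number is bounded by any function of the unrestricted one has been open since.
We answer this question positively: if $k$ cops catch the robber, then $\mathcal O(k^6)$ cops catch him monotonically.
It follows that DAG-width has an approximate duality with havens and is polynomially bounded in entanglement.
The proof takes the bound on isolating separators that G\"oke, Marx and Mnich [ICALP 2020] used for hitting long directed cycles, and turns it into a potential function for the game.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Seymour and Thomas~\cite{SeymourThomas1993} proved that $k$ cops who can catch a visible robber on an undirected graph can also do so monotonically.
Monotone strategies correspond to tree decompositions, and escape strategies correspond to havens.
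Their theorem is therefore the duality theorem for treewidth.

The game has a direct analogue on digraphs, in which the robber has to respect the directions of the arcs.
Berwanger, Dawar, Hunter and Kreutzer, and independently Obdr\v{z}\'alek, used it in 2006 to define \emph{DAG-width} (see their joint article~\cite{BerwangerEtAl2012}).
Let $\cn(G)$ be the least number of cops who win on the digraph $G$.
The DAG-width $\dagw(G)$ equals the least number who win monotonically.
It is the monotone strategies that give decompositions, and with them algorithms such as the one for parity games of bounded DAG-width~\cite{BerwangerEtAl2012}.

The two numbers can differ.
Kreutzer and Ordyniak~\cite{KreutzerOrdyniak2011} constructed digraphs for which the ratio $\dagw(G)/\cn(G)$ tends to $4/3$.
This left the following question~\cite{KreutzerOrdyniak2011,KaiserEtAl2014,AmiriEtAl2015}.
\begin{center}
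\fbox{\parbox{0.94\textwidth}{
\textsc{Monotonicity Problem for DAG-Width}\\[2pt]
Is there a function $g$ such that $\dagw(G)\le g(\cn(G))$ for every digraph $G$?}}
\end{center}
To our knowledge, all earlier upper bounds either depend on the number $n$ of vertices or assume that the given strategy is already monotone in a weak sense.

\subsection{Our contributions}

We show that $g$ exists and can be taken to be a polynomial.

\begin{theorem}
\label{thm:main}
If $k$ cops win the DAG-width game on a digraph $G$, then $2070\,(k+1)^6$ cops win it monotonically.
Thus $\cn(G)\le\dagw(G)\le 2070\,(\cn(G)+1)^6$.
\end{theorem}

We draw two consequences.
Every digraph of large DAG-width has a haven of large order (Corollary~\ref{cor:haven}).
This is an approximate directed version of the theorem of Seymour and Thomas.
Moreover, every class of bounded entanglement has bounded DAG-width (Corollary~\ref{cor:entanglement}).

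\subsection{Our methodology}

A monotone strategy cannot lift a cop whom the robber can still reach.
Suppose the robber is confined to a set $A$ with few out-neighbors.
Cops who were placed inside $A$ earlier may have to stay there, and we call them \emph{stranded}.
The whole difficulty is to keep their number bounded.

\begin{itemize}
\item By \textbf{submodularity}, we turn any winning strategy into a recursive cover of the digraph.
Each set of the cover has at most $k$ out-neighbors and is, up to $k$ vertices, the union of two further sets.
These two sets may overlap.

\item To separate the two sets we delete the out-neighbors of one of them, which strands up to $k$ vertices in the other.
We decide which one by counting \textbf{isolating families}.
G\"oke, Marx and Mnich~\cite{GokeEtAl2020} show that separators of size $k$ can single out only $2^{\mathcal O(k)}$ targets from one source.
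They use this to replace large sets of portal vertices by small sets of witnesses.
We observe that the number of such targets is superadditive over the two sets.
Hence we can arrange that stranding new vertices halves this number for the old ones.
After $\mathcal O(k)$ halvings the old ones no longer reach the robber's strong component.

\item Generations of stranded vertices that are cut off in this way have \textbf{almost disjoint paths} out of the current set.
So there are only $\mathcal O(k)$ of them, and we obtain an elimination order of width $\mathcal O(k^3)$.

\item An elimination order does not yet deal with a robber who leaves his strong component.
For him we use a \textbf{sweep with two pointers} along a chain of sets.
It strands new cops in just one strong component, which we make sure contains few old ones.
This step squares the bound.
\end{itemize}

\subsection{Related work}

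The closest earlier result is due to Kaiser, Kreutzer, Rabinovich and Siebertz~\cite{KaiserEtAl2014}; see also Amiri et al.~\cite{AmiriEtAl2015}.
They introduced \emph{weakly monotone} strategies, in which the robber may never return to a vertex where a cop was placed inside his strong component.
They proved that such strategies can be made monotone at quadratic cost, and deduced that bounded Kelly-width implies bounded DAG-width.
Our elimination orders are a static form of weakly monotone strategies, and the plan of passing through this notion is theirs.
Theorem~\ref{thm:strategy} is essentially their result.
We prove it in the form that we need, so that Theorem~\ref{thm:main} can be checked without translating between games.
The step that was missing, from arbitrary to weakly monotone strategies, consists of Theorems~\ref{thm:cover} and~\ref{thm:order}.

A weaker robber, who must stay in his strong component, leads to directed treewidth.
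For that game, robber-monotonicity costs a factor of about three~\cite{JohnsonEtAl2001}, whereas the cost of cop-monotonicity is unbounded~\cite{AmiriEtAl2015}.
Since directed treewidth is $\mathcal O(\cn(G))$, recursing on balanced separators gives $\dagw(G)=\mathcal O(\cn(G)\log n)$; compare Gruber~\cite{Gruber2012}.

The bound that we take from~\cite{GokeEtAl2020} also appears as the \emph{anti-isolation lemma} in work of Pilipczuk and Wahlstr\"om~\cite{PilipczukWahlstrom2018}.
Its arc version was sharpened by Hoppenworth, Saranurak and Wang~\cite{HoppenworthEtAl2025}.
Uncrossing by submodularity is a standard ingredient of monotonicity proofs~\cite{BienstockSeymour1991}.
Keeping a set of marked vertices small by repeatedly halving it is familiar from the approximation of treewidth~\cite{RobertsonSeymour1995}.

\medskip
\noindent\textbf{Structure of the paper.}
Section~\ref{sec:notions} defines the game.
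Section~\ref{sec:tools} states three tools, whose proofs are deferred to Section~\ref{sec:toolproofs}.
Section~\ref{sec:construction} proves Theorem~\ref{thm:main} in separate stages.
The corollaries are in Section~\ref{sec:consequences}, and open questions in Section~\ref{sec:discussion}.

\section{Notions and Notations}
\label{sec:notions}

Throughout, $G$ is a finite loop-less digraph with vertex set $V\neq\emptyset$, and $k\ge1$ is an integer.
Paths are directed and may have length zero.
Logarithms are binary.
We identify strong components with their vertex sets.
A \emph{source component} is a strong component that no arc enters.
For $r\notin X$, let $\Reach(X,r)$ be the set of vertices reachable from $r$ in $G-X$.

For $S\subseteq V$, let $N(S)$ be the set of vertices outside $S$ that have an in-neighbor in $S$, and let $f(S)=|N(S)|$.
Both always refer to the whole digraph $G$.
The function $f$ is the coverage function $|S\cup N(S)|$ minus the modular function $|S|$.
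Hence it is submodular:
\[
f(S\cap S')+f(S\cup S')\le f(S)+f(S').
\]
A set $L\subseteq A$ is \emph{closed in $A$} if there is no arc from $L$ to $A\setminus L$.

\paragraph{The game.}
The cops start on $X_0=\emptyset$, and the robber chooses a vertex $r_0$.
In each round the cops, who see $r_i$, announce a set $X_{i+1}$.
The robber then chooses
\[
r_{i+1}\in\Reach(X_i\cap X_{i+1},r_i)\setminus X_{i+1}.
\]
He is caught if there is no such vertex.
We say that \emph{$k$ cops win} if they can force his capture with $|X_i|\le k$ for all $i$.
They win \emph{monotonically} if they can also ensure that $\Reach(X_{i+1},r_{i+1})\subseteq\Reach(X_i,r_i)$ in every round.
The least such numbers $k$ are $\cn(G)$ and $\dagw(G)$.
By~\cite{BerwangerEtAl2012}, the latter is the minimum width of a DAG decomposition of $G$.

\section{Technical Tools}
\label{sec:tools}

The lemmas of this section are proved in Section~\ref{sec:toolproofs}.

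\subsection{Isolating Families}

The following consequence of the bound on important separators is the only external result used in the proof of Theorem~\ref{thm:main}.

\begin{proposition}[{\cite[Section~5.1]{GokeEtAl2020}}]
\label{prop:isolation}
Let $y,t_1,\dots,t_r$ be vertices of a digraph $G$, and let $S_1,\dots,S_r$ be vertex sets of size at most $k$.
Suppose that $t_j$ is reachable from $y$ in $G-S_i$ if and only if $i=j$.
Then $r\le(k+1)4^{k+1}$.
\end{proposition}

\begin{definition}
Let $Y,T,A\subseteq V$.
Pairs $(t_1,B_1),\dots,(t_r,B_r)$ form an \emph{isolating family} for $(Y,T,A)$ if, for every $i$,
\begin{itemize}[nosep]
\item $B_i\subseteq A$ and $f(B_i)\le k$,
\item $t_i\in T\cap B_i$, and $t_i$ is reachable in $G[B_i]$ from a vertex of $Y\cap B_i$,
\item $t_j\notin B_i$ for all $j\ne i$.
\end{itemize}
Let $\varphi(Y,T,A)$ be the largest size of such a family.
\end{definition}

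\begin{lemma}
\label{lem:potential}
The function $\varphi$ is non-decreasing in each argument, and the following hold.
\begin{enumerate}[label=(\alph*),nosep]
\item $\varphi(Y,T,A)\le|Y|\,(k+1)4^{k+1}$.
\item If $A_1,A_2\subseteq A$, then $\varphi(Y,T\setminus A_2,A_1)+\varphi(Y,T\setminus A_1,A_2)\le\varphi(Y,T,A)$.
\item If $f(A)\le k$ and $\varphi(Y,T,A)=0$, then $G[A]$ has no path from $Y\cap A$ to $T\cap A$.
\end{enumerate}
\end{lemma}

\subsection{Tight Sets and Hulls}

\begin{definition}
A set $B\subseteq A$ is \emph{tight in $A$} if $f(S\cap B)\le f(S)$ for all $S\subseteq A$.
For $T\subseteq A$, a \emph{hull of $T$ in $A$} is a set $B$ with $T\subseteq B\subseteq A$ that minimizes $f(B)$ and, subject to this, $|B|$.
\end{definition}

\begin{lemma}
\label{lem:tight}
Every hull in $A$ and every closed subset of $A$ is tight in $A$.
If $B$ is tight in $A$, then $B\cap A'$ is tight in $A'$ for every $A'\subseteq A$, and every set that is tight in $B$ is tight in $A$.
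\end{lemma}

\subsection{Elimination Orders}

Fix a linear order $\prec$ of $V$, and think of deleting the vertices of a set $A$ in this order.
For $v\in A$, let $C_A(v)$ be the strong component of $v$ in $G[\{u\in A: u\succeq v\}]$, and let
\[
Z_A(v)=\{u\in A: u\prec v\text{ and }v\in C_A(u)\}.
\]
Thus $Z_A(v)$ consists of the earlier vertices that were in the strong component of $v$ when they were deleted.

\begin{definition}
A set $A$ is \emph{$K$-admissible} if for every $v\in A$ there is a set $S$ with
\[
C_A(v)\subseteq S\subseteq A\setminus Z_A(v)\qquad\text{and}\qquad f(S)\le K.
\]
If $V$ is $K$-admissible, we call $\prec$ an \emph{elimination order of width at most $K$}.
\end{definition}

\begin{lemma}
\label{lem:admissible}
Let $A$ be $K$-admissible.
\begin{enumerate}[label=(\alph*),nosep]
\item Every set that is tight in $A$ is $K$-admissible.
\item If $u$ is the first vertex of a source component of $G[A]$, then $A\setminus\{u\}$ is $K$-admissible.
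\item For every strong component $E$ of $G[A]$ there is a set $S$ with $E\subseteq S\subseteq A$ and $f(S)\le K$.
\end{enumerate}
\end{lemma}

\section{Constructing a Monotone Strategy}
\label{sec:construction}

\subsection{Proof Outline}

Section~\ref{sec:covers} turns a winning strategy for $k$ cops into a nested cover.
Section~\ref{sec:orders} turns the cover into an elimination order of width $K=\mathcal O(k^3)$.
Section~\ref{sec:sweep} describes a maneuver for the cops that needs only a chain of sets with few out-neighbors.
Section~\ref{sec:strategy} obtains such chains from the elimination order and catches the robber with $\mathcal O(K^2)$ cops.

\subsection{From Strategies to Nested Covers}
\label{sec:covers}

\begin{definition}
A \emph{nested $k$-cover} is a finite rooted tree whose nodes are labeled by sets $A\subseteq V$ with $f(A)\le k$, subject to two conditions.
Every leaf has label $\emptyset$.
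Every other node, with label $A$ say, has two children, and their labels $A_1,A_2\subseteq A$ satisfy $|A\setminus(A_1\cup A_2)|\le k$.
A set is \emph{covered} if it is contained in the root label of some nested $k$-cover.
\end{definition}

\begin{lemma}
\label{lem:union}
Let $S_1$ and $S_2$ be covered, and let $|X|\le k$.
Then every set $S\subseteq S_1\cup S_2\cup X$ with $f(S)\le k$ is covered.
\end{lemma}
\begin{proof}
Take nested $k$-covers with root labels $A_1\supseteq S_1$ and $A_2\supseteq S_2$.
Join them under a new root labeled $U=A_1\cup A_2\cup X$.
Let $B$ be a hull of $S$ in $U$, and intersect every label with $B$.
The root label becomes $B\supseteq S$, and $f(B)\le f(S)\le k$.
Every other label $A$ becomes $A\cap B$, and $f(A\cap B)\le f(A)\le k$ by Lemma~\ref{lem:tight}.
The two conditions of the definition are preserved by intersecting.
\end{proof}

\begin{theorem}
\label{thm:cover}
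If $k$ cops win on $G$, then there is a nested $k$-cover with root label $V$.
\end{theorem}
\begin{proof}
Let $X$ and $X'$ range over the sets of at most $k$ vertices.
Let $\Win_j(X)$ be the set of vertices $r\notin X$ such that $k$ cops starting on $X$ catch a robber starting on $r$ within $j$ rounds.
Then $\Win_0(X)=\emptyset$ and $\Win_{j+1}(X)=\bigcup_{X'}T_j(X,X')$, where
\[
T_j(X,X')=\{r\notin X:\Reach(X\cap X',r)\subseteq X'\cup\Win_j(X')\}.
\]
We show by induction on $j$ that all sets $\Win_j(X)$ are covered.
This is clear for $j=0$.

If $r\in T_j(X,X')$ has an out-neighbor $r'\notin X$, then $\Reach(X\cap X',r')\subseteq\Reach(X\cap X',r)$, so $r'\in T_j(X,X')$.
Hence $N(T_j(X,X'))\subseteq X$.
Also $T_j(X,X')\subseteq X'\cup\Win_j(X')$.
So $T_j(X,X')$ is covered by induction and Lemma~\ref{lem:union}.
For fixed $X$, every union of such sets has all its out-neighbors in $X$.
Adding the sets one at a time and applying Lemma~\ref{lem:union} shows that $\Win_{j+1}(X)$ is covered.

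The game has finitely many positions and the cops win it.
Thus $\Win_j(\emptyset)=V$ for some $j$.
\end{proof}

\subsection{From Nested Covers to Elimination Orders}
\label{sec:orders}

\begin{theorem}
\label{thm:order}
If there is a nested $k$-cover with root label $V$, then $G$ has an elimination order of width at most $11(k+1)^3$.
\end{theorem}
\begin{proof}
Write $\kappa=k+1$.
We delete the vertices of $G$ by processing \emph{tasks}.
A task consists of a strong component $C$ of the remaining digraph, a node of the cover with label $A\supseteq C$, and two vertex sets $Y$ and $Y^{\mathrm{new}}$.
Its \emph{potential} is $\varphi(Y,C,A)$.
At the start there is one task for each strong component of $G$, with the root of the cover and $Y=Y^{\mathrm{new}}=\emptyset$.

A task is processed as follows.
Its node is not a leaf, since $A\ne\emptyset$.
By Lemma~\ref{lem:potential}(b) we can name the labels $A_1,A_2$ of the two children so that
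\begin{equation}
\label{eq:half}
\varphi(Y,C\setminus A_1,A_2)\le\tfrac12\,\varphi(Y,C,A).
\end{equation}
Delete, in any order, the at most $2k$ vertices of
\[
D=C\cap\bigl(N(A_1)\cup(A\setminus(A_1\cup A_2))\bigr).
\]
Each strong component $C'$ of $G[C\setminus D]$ avoids $N(A_1)$, so it is contained in $A_1$ or disjoint from $A_1$.
It gets a new task, which inherits $Y$ and $Y^{\mathrm{new}}$.
\begin{itemize}
\item \emph{Heavy step:} $C'\subseteq A_1$.
The new task uses the child labeled $A_1$.
The potential does not increase, and $D\cap A_1=\emptyset$.
\item \emph{Light step:} $C'\subseteq A_2\setminus A_1$.
The new task uses the child labeled $A_2$.
By~\eqref{eq:half} the potential is at least halved.
We add $D\cap A_2$ to the set $Y^{\mathrm{new}}$ of the new task.
These are at most $k$ vertices, as they lie in $N(A_1)$.
\end{itemize}
If the potential of the new task is now $0$, we say that the step \emph{ends an epoch}.
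In that case we replace its pair $(Y,Y^{\mathrm{new}})$ by $(Y^{\mathrm{new}},\emptyset)$.

Every step descends in the cover, so all vertices are eventually deleted.
Let $\prec$ be the order of deletion.

Fix a task with component $C$ and label $A$, and consider the steps that lead to it from an initial task.
They are divided into epochs $1,\dots,q$.
The last epoch is unfinished and may have no steps.
Let $C^e$ and $A^e$ be the component and the label at the start of epoch $e$.
Both sequences are decreasing under inclusion.
Let $Y_e$ be the set of vertices added to $Y^{\mathrm{new}}$ during epoch $e$, and let $Y_0=\emptyset$.
Then $Y_e\subseteq C^e$, and $Y=Y_{e-1}$ throughout epoch $e$.

\begin{claim}
\label{claim:size}
We have $|Y_e|\le5\kappa^2$ for all $e$.
\end{claim}
\begin{claimproof}
We use induction on $e$.
By Lemma~\ref{lem:potential}(a), the potential at the start of epoch $e$ is at most $5\kappa^3 4^{\kappa}$.
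Let the epoch have $\ell$ light steps.
If $\ell\ge2$, then just before the last of them the potential has been halved $\ell-1$ times and is still at least $1$.
Using $\log\kappa\le\kappa-1$, we get in all cases
\[
\ell\le1+\log(5\kappa^34^\kappa)\le 1+3+3(\kappa-1)+2\kappa=5\kappa+1.
\]
Thus $|Y_e|\le(\kappa-1)(5\kappa+1)\le5\kappa^2$.
\end{claimproof}

\begin{claim}
\label{claim:number}
At most $2k$ indices $e\le q-2$ satisfy $Y_e\cap A\ne\emptyset$.
\end{claim}
\begin{claimproof}
Let $e\le q-2$ and $y\in Y_e\cap A$.
As $G[C^e]$ is strongly connected, it contains a path $P$ from $y$ to $C^{e+2}$ that meets $C^{e+2}$ only in its last vertex.
Epoch $e+1$ has ended, so $\varphi(Y_e,C^{e+2},A^{e+2})=0$.
By Lemma~\ref{lem:potential}(c), some vertex of $P$ lies outside $A^{e+2}$, and hence outside $A$.
It is not the last vertex, because $C^{e+2}\subseteq A^{e+2}$.
So the first vertex of $P$ outside $A$ belongs to
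\[
N(A)\cap(C^e\setminus C^{e+2}).
\]
Each vertex lies in at most two of the sets $C^e\setminus C^{e+2}$, and $|N(A)|\le k$.
\end{claimproof}

Let $Z$ be the set of vertices deleted in the steps that lead to our task.
A vertex of $Z\cap A$ lies in the label chosen by the step that deleted it.
That step was therefore light, and the vertex lies in some $Y_e$.
By Claims~\ref{claim:size} and~\ref{claim:number},
\[
|Z\cap A|\le(2k+2)\cdot5\kappa^2=10\kappa^3.
\]

Now let $v$ belong to the set $D$ deleted by our task.
For every vertex $u$, the set $C_V(u)$ lies in the component of the task that deletes $u$.
The only tasks whose component contains $v$ are ours and those that lead to it.
Hence $C_V(v)\subseteq A$ and $Z_V(v)\subseteq Z\cup D$.
The set $S=A\setminus Z_V(v)$ contains $C_V(v)$ and satisfies
\[
f(S)\le f(A)+|Z\cap A|+|D|\le10\kappa^3+3k\le11\kappa^3.\qedhere
\]
\end{proof}

\subsection{Sweeping a Chain}
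\label{sec:sweep}

We describe monotone strategies by \emph{states} $(R,X)$ with $X\subseteq R$.
In such a state the cops occupy exactly $N(R)\cup X$, and the robber is in $R\setminus X$.
We call $R$ the \emph{region}.
The cops on $X$ are the stranded ones.
We use two kinds of moves.
\begin{itemize}
\item \emph{Place:} for $X\subseteq X'\subseteq R$, go to $(R,X')$.
\item \emph{Shrink:} if $R'\subseteq R$ contains the robber and $N(R')\cap R\subseteq X$, go to $(R',X\cap R')$.
\end{itemize}
Placing only adds cops, so it is monotone.
Shrinking only lifts cops, since $N(R')\subseteq N(R)\cup X$.
The lifted cops are outside $R'\cup N(R')$, while the cops on $N(R')$ keep the robber in $R'$.
So shrinking is monotone too.
If the robber is caught during a move the cops have won, and we do not mention this case again.

\begin{lemma}
\label{lem:sweep}
Let $A_0\supseteq A_1\supseteq\dots\supseteq A_m=\emptyset$ satisfy $f(A_t)\le w$ for all $t$, and let $\Lambda_t=A_t\setminus A_{t+1}$.
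From a state $(A_0,Y)$, at most $6w+|Y|$ cops can reach a state $(F,(Y\cap F)\cup X)$ such that, for some $s<m$,
\begin{enumerate}[label=(\roman*),nosep]
\item $F$ is tight in $A_s$,
\item $X\subseteq\Lambda_s$ and $|X|\le2w$,
\item $F$ is a hull of $F\cap\Lambda_s$ in $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
We keep the cop on a vertex of $Y$ as long as that vertex is in the region.
This costs at most $|Y|$ cops and invalidates no move, so we omit $Y$ from the notation.

A \emph{checkpoint} is a state $(F,X)$ together with an index $s<m$ and a set $W$ of size at most $w$, such that
\[
F\text{ is tight in }A_s\qquad\text{and}\qquad X\subseteq\Lambda_s\cap(N(A_{s+1})\cup W).
\]
The initial state is a checkpoint with $s=0$ and $W=\emptyset$.
Every checkpoint satisfies (i) and (ii).
It suffices to show that from a checkpoint violating (iii) the cops can reach one with a smaller value of $|F|+m-s$.

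Let $B$ be a hull of $F\cap\Lambda_s$ in $F$.
As (iii) fails, $B\ne F$, and so $s+1<m$.
By Lemma~\ref{lem:tight}, $B$ is tight in $A_s$.
For $s\le i\le t\le m$ put
\[
R_{i,t}=(B\cap A_i)\cup(F\cap A_t).
\]
Tightness gives $f(R_{i,t})\le2w$.
Moreover $R_{s,s+1}=F$, since $F\cap\Lambda_s\subseteq B$.

Start with $(i,t)=(s,s+1)$, $X_1=X$ and $X_2=\emptyset$.
While $i<t<m$, the cops maintain a state $(R_{i,t},X_1\cup X_2)$ with
\begin{equation}
\label{eq:pointers}
X_1\subseteq\Lambda_i\cap(N(A_{i+1})\cup W),\qquad
X_2\subseteq(\Lambda_t\setminus B)\cap(N(A_{t+1})\cup N(B)).
\end{equation}
Since $f(B)\le f(A_s)\le w$, such a state uses at most $6w$ cops.
For $i<t<m$ we have
\[
R_{i,t}\setminus R_{i+1,t}=B\cap\Lambda_i,\qquad
R_{i,t}\setminus R_{i,t+1}=(F\cap\Lambda_t)\setminus B.
\]
These two sets are disjoint, so $R_{i,t}=R_{i+1,t}\cup R_{i,t+1}$.
By a placing move, add $N(R_{i+1,t})\cap R_{i,t}$ to $X_1$ and $N(R_{i,t+1})\cap R_{i,t}$ to $X_2$.
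This preserves~\eqref{eq:pointers}, because $R_{i+1,t}\subseteq A_{i+1}$ and $R_{i,t+1}\subseteq B\cup A_{t+1}$.
If the robber is now in $R_{i+1,t}$, shrink to this set, which empties $X_1$.
Otherwise shrink to $R_{i,t+1}$, which empties $X_2$.

The loop ends in one of two ways.
If $t$ reaches $m$, the state is $(B\cap A_i,X_1)$.
This is a checkpoint with index $i\ge s$ and set $W$, and its region is smaller than $F$.
If $i$ reaches $t$, the state is $(F\cap A_t,X_2)$.
This is a checkpoint with index $t>s$ and set $N(B)$.
In both cases the required tightness follows from Lemma~\ref{lem:tight}.
\end{proof}

\subsection{From Elimination Orders to Monotone Strategies}
\label{sec:strategy}

Fix an elimination order of width at most $K$, and write \emph{admissible} for $K$-admissible.
Put
\[
w=4K+3\qquad\text{and}\qquad p=4w.
\]
A sweep strands at most $2w=p/2$ new cops, all in one layer $\Lambda_s$.
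We now build a chain whose layers have room for them.

\begin{lemma}
\label{lem:chain}
Let $A$ be admissible with $f(A)\le K+1$.
Let $Y\subseteq A$ have at most $p$ vertices in each strong component of $G[A]$.
Then there is a chain $A=A_0\supseteq\dots\supseteq A_m=\emptyset$ with $f(A_t)\le w$ for all $t$ and with the following property.
For every $t<m$ there are an admissible set $U_t$ that is closed in $A_t$, and a source component $E_t$ of $G[U_t]$, such that $\Lambda_t=A_t\setminus A_{t+1}\subseteq E_t$ and
\begin{equation}
\label{eq:room}
|Y\cap E_t|\le p/2\qquad\text{or}\qquad\Lambda_t\text{ consists of the first vertex of }E_t.
\end{equation}
\end{lemma}
\begin{proof}
We remove the strong components of $G[A]$ in topological order, sources first.
Let $C$ be the current component and $L$ the union of the later ones.
Both $L$ and $L\cup C$ are closed in $A$.
So they are admissible and have at most $K+1$ out-neighbors.

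To get from $L\cup C$ to $L$, we maintain that the last set $H$ of the chain is admissible and satisfies $L\subseteq H\subseteq L\cup C$ and $f(H)\le2K+2$.
Suppose that $H\ne L$.
Let $E^1,\dots,E^r$ be the strong components of $G[H\setminus L]$ in topological order.
Put $U^i=E^i\cup\dots\cup E^r\cup L$ and $U^{r+1}=L$.
Each $U^i$ is closed in $H$, so it is admissible and $f(U^i)\le2K+2$.
For $i\le r$, the set $E^i$ is a source component of $G[U^i]$.

If $|Y\cap E^1|\le p/2$, append $U^2$ to the chain and continue with $H=U^2$.
For this step take $(U_t,E_t)=(U^1,E^1)$.

Otherwise $|Y\cap E^i|\le p/2$ for all $i\ge2$, since $|Y\cap C|\le p$.
Let $B$ be a hull of $L\cup E^1$ in $H$.
It is admissible, and Lemma~\ref{lem:admissible}(c) gives $f(B)\le f(L)+K\le2K+1$.
Extend the chain by
\[
H=B\cup U^2\supseteq B\cup U^3\supseteq\dots\supseteq B\cup U^{r+1}=B.
\]
Each of these sets has at most $4K+3=w$ out-neighbors.
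The step from $B\cup U^i$ to $B\cup U^{i+1}$ removes $E^i\setminus B$, and for it we take $(U_t,E_t)=(U^i,E^i)$.

Finally, $E^1$ is a source component of $G[B]$.
Let $u$ be its first vertex, and append $B\setminus\{u\}$ with $(U_t,E_t)=(B,E^1)$.
This set is admissible by Lemma~\ref{lem:admissible}(b) and has at most $2K+2$ out-neighbors.
Continue with $H=B\setminus\{u\}$.
In both cases $H$ has become smaller, so we eventually reach $L$.
\end{proof}

\begin{theorem}[compare~\cite{KaiserEtAl2014,AmiriEtAl2015}]
\label{thm:strategy}
If $G$ has an elimination order of width at most $K$, then $\dagw(G)\le(4K+3)(4K+10)$.
\end{theorem}
\begin{proof}
Call a state $(A,Y)$ \emph{good} if $A$ is admissible, $f(A)\le K+1$, and there is a partition $\mathcal P$ of $V$ such that
\begin{enumerate}[label=(P\arabic*),nosep]
\item every strong component of $G[A]$ is contained in a class of $\mathcal P$,
\item every class contains at most $p$ vertices of $Y$,
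\item every $y\in Y$ has a path, within its class, to a vertex outside $A$.
\end{enumerate}
The initial state $(V,\emptyset)$ is good, with $\mathcal P=\{V\}$.
By (P3), each class that meets $Y$ also meets $N(A)$.
So every good state has $|Y|\le p(K+1)$.
We show that from a good state the cops can reach a good state with a smaller region, using at most
\[
6w+p(K+1)=(4K+3)(4K+10)
\]
cops.
This proves the theorem.

By (P1) and (P2), Lemma~\ref{lem:chain} applies.
Sweep its chain by Lemma~\ref{lem:sweep}, obtaining $F$, $X$ and $s$.
Write $U=U_s$ and $E=E_s$, and let $u$ be the first vertex of $E$.

\begin{claim}
We have $F\subseteq U$ and $f(F)\le K$.
\end{claim}
\begin{claimproof}
The set $F\cap U$ contains $F\cap\Lambda_s$.
As $U$ is closed in $A_s$, we have $f(F\cap U)\le f(F)$.
So Lemma~\ref{lem:sweep}(iii) gives $F\cap U=F$.
By Lemma~\ref{lem:admissible}(c), there is a set $S$ with $\Lambda_s\subseteq E\subseteq S\subseteq U$ and $f(S)\le K$.
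Properties (iii) and (i) of Lemma~\ref{lem:sweep} now give $f(F)\le f(F\cap S)\le f(S)\le K$.
\end{claimproof}

Let $A'=F\setminus\{u\}$ and $Y'=(Y\cup X)\cap A'$.
If $u\in F$, place a cop on $u$ and shrink to $A'$.
This needs at most $K+2w+|Y|+1\le6w+|Y|$ cops.
The state is now $(A',Y')$, and $A'\subsetneq A$ because $u\notin A'$.

It remains to check that this state is good.
We have $f(A')\le K+1$.
The set $U\setminus\{u\}$ is admissible by Lemma~\ref{lem:admissible}(b), and $A'=F\cap(U\setminus\{u\})$ is tight in it.
So $A'$ is admissible.
Form $\mathcal P'$ by removing the vertices of $E$ from their classes and making $E$ a new class.

Every strong component of $G[A']$ lies in a class of $\mathcal P$.
As $A'\subseteq U$, it is also contained in $E$ or disjoint from $E$.
This gives (P1).

As $X\subseteq\Lambda_s\subseteq E$, property (P2) has to be checked only for the class $E$.
In the first case of~\eqref{eq:room} we have $|Y'\cap E|\le p/2+2w=p$.
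In the second case $X\subseteq\{u\}$, so $Y'\subseteq Y$.
Then $|Y'\cap E|\le p$, since $E$ lies in a class of $\mathcal P$.

For (P3), a vertex $y\in Y'\cap E$ has a path in $G[E]$ to $u\notin A'$.
A vertex $y\in Y'\setminus E$ belongs to $Y$.
Take its old path and stop at the first vertex outside $U$.
This path ends outside $A'$.
It avoids $E$, because $E$ is a source component of $G[U]$.
Hence it stays in the new class of $y$.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $k$ cops win, and let $\kappa=k+1\ge2$.
By Theorems~\ref{thm:cover} and~\ref{thm:order}, $G$ has an elimination order of width at most $11\kappa^3$.
Theorem~\ref{thm:strategy} gives
\[
\dagw(G)\le(44\kappa^3+3)(44\kappa^3+10)\le45\kappa^3\cdot46\kappa^3=2070\,\kappa^6.\qedhere
\]
\end{proof}

\section{Technical Tools Proofs}
\label{sec:toolproofs}

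\subsection{Isolating Families}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
Enlarging $Y$, $T$ or $A$ keeps a family isolating, so $\varphi$ is non-decreasing.

(a) Assign to each pair $(t_i,B_i)$ a vertex of $Y\cap B_i$ that reaches $t_i$ in $G[B_i]$.
Consider the pairs assigned to one vertex $y$, and put $S_i=N(B_i)$.
In $G-S_i$ the vertex $y$ reaches $t_i$ and reaches nothing outside $B_i$.
In particular it reaches no $t_j$ with $j\ne i$.
By Proposition~\ref{prop:isolation}, at most $(k+1)4^{k+1}$ pairs are assigned to $y$.

(b) Take largest isolating families for $(Y,T\setminus A_2,A_1)$ and for $(Y,T\setminus A_1,A_2)$.
Let $(t,B)$ belong to the first and $(t',B')$ to the second.
Then $t\notin A_2\supseteq B'$ and $t'\notin A_1\supseteq B$.
So the families are disjoint, and their union is an isolating family for $(Y,T,A)$.

(c) If such a path ends in $t$, then the single pair $(t,A)$ is an isolating family.
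\end{proof}

\subsection{Tight Sets and Hulls}

\begin{proof}[Proof of Lemma~\ref{lem:tight}]
Let $S\subseteq A$.
If $B$ is a hull in $A$, then $f(S\cup B)\ge f(B)$, and submodularity gives $f(S\cap B)\le f(S)$.
If $L$ is closed in $A$, then no arc leads from $S\cap L$ to $S\setminus L$, so $N(S\cap L)\subseteq N(S)$.

Now let $B$ be tight in $A$.
For $S\subseteq A'\subseteq A$ we have $f(S\cap(B\cap A'))=f(S\cap B)\le f(S)$.
If $B'$ is tight in $B$ and $S\subseteq A$, then $f(S\cap B')\le f(S\cap B)\le f(S)$.
\end{proof}

\subsection{Elimination Orders}

\begin{proof}[Proof of Lemma~\ref{lem:admissible}]
For $v\in A$, let $S_v$ be a set as in the definition of admissibility.
If $v\in B\subseteq A$, then $C_B(v)\subseteq C_A(v)$ and $Z_B(v)\subseteq Z_A(v)$.

(a) If $B$ is tight in $A$ and $v\in B$, use the set $S_v\cap B$.

(b) Let $E$ be the source component, so that $C_A(u)=E$.
For $v\in E\setminus\{u\}$ we have $u\in Z_A(v)$, so $S_v$ avoids $u$ and can be used again.
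For $v\in A\setminus E$ use $S_v\setminus E$.
It contains $C_A(v)$, and $f(S_v\setminus E)\le f(S_v)$ because $A\setminus E$ is closed in $A$.

(c) Take $S_v$, where $v$ is the first vertex of $E$.
\end{proof}

\section{Consequences for Havens and Entanglement}
\label{sec:consequences}

A \emph{$k$-haven} for the DAG-width game assigns a non-empty set $h(X)\subseteq V\setminus X$ to every set $X$ of at most $k$ vertices.
It is required that $\Reach(X\cap X',r)$ meets $h(X')$ for all such $X,X'$ and all $r\in h(X)$.

\begin{corollary}
\label{cor:haven}
If $G$ has a $k$-haven, then $\dagw(G)>k$.
If it has none, then $\dagw(G)\le2070\,(k+1)^6$.
\end{corollary}
\begin{proof}
Given a $k$-haven, the robber escapes from $k$ cops by keeping $r_i\in h(X_i)$.
Conversely, suppose that $k$ cops do not win.
Let $h(X)$ be the set of vertices outside $X$ from which he escapes when the cops start on $X$.
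Then $h(\emptyset)\neq\emptyset$, and from every $r\in h(X)$ he can answer each announcement $X'$ by moving into $h(X')$.
So $h$ is a $k$-haven.
The second statement now follows from Theorem~\ref{thm:main}.
\end{proof}

Entanglement was introduced by Berwanger and Gr\"adel~\cite{BerwangerGradel2005}.
A thief chooses a starting vertex, and $k$ detectives start outside the digraph.
In each round the detectives either stay where they are or move one of their number to the thief's vertex.
The thief must then move along an arc to an unoccupied vertex, and he loses if he cannot.
The \emph{entanglement} $\ent(G)$ is the least $k$ for which the detectives win.

\begin{corollary}
\label{cor:entanglement}
Every digraph $G$ satisfies $\dagw(G)\le2070\,(\ent(G)+2)^6$.
\end{corollary}
\begin{proof}
It suffices to show $\cn(G)\le\ent(G)+1$.
This was observed in~\cite{BerwangerEtAl2012}, and we recall the argument.
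The cops simulate a winning strategy of the detectives against a thief who starts on the robber's vertex.
They occupy the detectives' set $X$ and maintain that the robber is in $\Reach(X,v)$, where $v$ is the thief's vertex.

An additional cop lands on $v$.
Unless the robber is caught, $G-X$ now has a path of positive length from $v$ to him.
Let $X'\subseteq X\cup\{v\}$ be the detectives' next set, and let the thief move to the second vertex $v'$ of this path.
Lift all cops outside $X'$.
The robber is then in $\Reach(X',v')$.
The thief cannot move forever, so the robber is caught.
\end{proof}

\section{Discussion}
\label{sec:discussion}

We have shown that the monotone and the unrestricted cop number of the DAG-width game are polynomially related.
To prove that a class of digraphs has bounded DAG-width, it is now enough to give any winning strategy for a bounded number of cops.

We do not determine the exact order of growth.
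The lower bound of Kreutzer and Ordyniak is linear, and we have no reason to think that the exponent $6$ is optimal.
It comes from three factors of $k$ in Theorem~\ref{thm:order} (vertices per light step, light steps per epoch, and epochs) and from the squaring in Theorem~\ref{thm:strategy}.
Is $\dagw(G)=\mathcal O(\cn(G))$?

The proof also shows that the least $k$ for which $V$ has a nested $k$-cover is polynomially equivalent to DAG-width.
This parameter is defined by the submodular function $f$ alone.
Can it be approximated in time $g(k)\cdot n^{\mathcal O(1)}$ for some function $g$?
That would give a fixed-parameter approximation for DAG-width.

\begin{thebibliography}{99}

\bibitem{AmiriEtAl2015}
S.~A. Amiri, {\L}.~Kaiser, S.~Kreutzer, R.~Rabinovich, and S.~Siebertz.
Graph searching games and width measures for directed graphs.
In \emph{Proc. STACS}, 2015.

\bibitem{BerwangerEtAl2012}
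D.~Berwanger, A.~Dawar, P.~Hunter, S.~Kreutzer, and J.~Obdr\v{z}\'alek.
The DAG-width of directed graphs.
\emph{J. Combin. Theory Ser. B}, 102, 2012.

\bibitem{BerwangerGradel2005}
D.~Berwanger and E.~Gr\"adel.
Entanglement: a measure for the complexity of directed graphs with applications to logic and games.
In \emph{Proc. LPAR 2004}, 2005.

\bibitem{BienstockSeymour1991}
D.~Bienstock and P.~D. Seymour.
Monotonicity in graph searching.
\emph{J. Algorithms}, 12, 1991.

\bibitem{GokeEtAl2020}
A.~G\"oke, D.~Marx, and M.~Mnich.
Hitting long directed cycles is fixed-parameter tractable.
In \emph{Proc. ICALP}, 2020. Full version: arXiv:2003.05267.

\bibitem{Gruber2012}
H.~Gruber.
Digraph complexity measures and applications in formal language theory.
\emph{Discrete Math. Theor. Comput. Sci.}, 14, 2012. arXiv:1111.5357.

\bibitem{HoppenworthEtAl2025}
G.~Hoppenworth, T.~Saranurak, and B.~Wang.
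Near-optimal fault-tolerant strong connectivity preservers.
arXiv:2510.02562, 2025.

\bibitem{JohnsonEtAl2001}
T.~Johnson, N.~Robertson, P.~D. Seymour, and R.~Thomas.
Directed tree-width.
\emph{J. Combin. Theory Ser. B}, 82, 2001.

\bibitem{KaiserEtAl2014}
{\L}.~Kaiser, S.~Kreutzer, R.~Rabinovich, and S.~Siebertz.
Directed width measures and monotonicity of directed graph searching.
arXiv preprint, 2014.

\bibitem{KreutzerOrdyniak2011}
S.~Kreutzer and S.~Ordyniak.
Digraph decompositions and monotonicity in digraph searching.
\emph{Theoret. Comput. Sci.}, 412, 2011. Conference version in \emph{Proc. WG}, 2008.

\bibitem{PilipczukWahlstrom2018}
M.~Pilipczuk and M.~Wahlstr\"om.
Directed multicut is W[1]-hard, even for four terminal pairs.
\emph{ACM Trans. Comput. Theory}, 10, 2018.

\bibitem{RobertsonSeymour1995}
N.~Robertson and P.~D. Seymour.
Graph minors. XIII. The disjoint paths problem.
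\emph{J. Combin. Theory Ser. B}, 63, 1995.

\bibitem{SeymourThomas1993}
P.~D. Seymour and R.~Thomas.
Graph searching and a min-max theorem for tree-width.
\emph{J. Combin. Theory Ser. B}, 58, 1993.

\end{thebibliography}

\end{document}
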